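\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\jcb}{\mathrm{jcb}}
\newcommand{\re}{\operatorname{Re}}

\title{The Noncommutative Grothendieck Inequality\\
with Values in $L^p$, $0\le p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the inequality of Pisier and Haagerup for bilinear forms on
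$C^*$-algebras to bilinear maps with values in the non-locally convex spaces
$L^p$, $0\le p<1$. The algebras are arbitrary; in particular, no approximation
property is assumed. The operator space Grothendieck inequality extends in the
same way. As an application we show that every continuous bilinear map from a
product of two $C^*$-algebras into $L^0$ linearizes on the projective tensor
product and factors through weak $L^1$.
\end{abstract}

\section{Introduction}

Grothendieck \cite{Gro} proved his inequality for bilinear forms on spaces of
continuous functions and conjectured a version for $C^*$-algebras. The
conjecture was confirmed by Pisier \cite{Pis78} under an approximability
assumption and by Haagerup \cite{Haa} in general. Their theorem says that a
bounded bilinear form $\Phi$ on a product $A\times B$ of $C^*$-algebras
satisfies
\begin{equation}\label{GT}
\Big\|\sum_k\Phi(a_k,b_k)\Big\|\le K\,\|\Phi\|\,
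\Big\|\sum_k\frac{a_k^*a_k+a_ka_k^*}{2}\Big\|^{1/2}
\Big\|\sum_k\frac{b_k^*b_k+b_kb_k^*}{2}\Big\|^{1/2}
\end{equation}
for all finite families $(a_k)$ in $A$ and $(b_k)$ in $B$. An operator space
version was later found by Pisier and Shlyakhtenko \cite{PS} and by Haagerup
and Musat \cite{HM}. We refer to \cite{Pis12} for a survey.

By the Hahn--Banach theorem, (\ref{GT}) remains true if $\Phi$ takes its values
in a Banach space. This argument is lost for the spaces $L^p$, $0\le p<1$, which
may have no nonzero continuous functionals. Yet $L^0$ is the natural range for
a random bilinear form that is only known to be bounded in probability. For
\emph{linear} maps from $C(K)$ into $L^p$ the analogue of Grothendieck's theorem
is contained in the work of Maurey \cite{Mau}, and Kalton and Tam \cite{KT}
treated more general domains under approximation assumptions. The bilinear
problem was raised by Kalton \cite{Kal05}. He showed that decoupling of
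Rademacher chaos is permitted in $L^p$, $0<p<1$, but not in the Schatten class
$S_p$, and he related this to a possible extension of Grothendieck's inequality
to quasi-Banach spaces. Decoupling bounds the diagonal sum
$\sum_k\Phi(e_k,e_k)$ of a bilinear map on $\ell^\infty_n\times\ell^\infty_n$,
which is the case of (\ref{GT}) with commuting, disjointly supported elements.

We prove that the extension exists in the full generality of Haagerup's theorem:
\emph{for $0<p<1$, inequality {\rm(\ref{GT})} holds for all $C^*$-algebras $A,B$
and all bounded bilinear maps $\Phi:A\times B\to L^p$, with a constant that
depends only on $p$} (Theorem \ref{thm_main}). The operator space inequality
and a version for $L^0$ follow (Theorems \ref{thm_jcb} and \ref{thm_L0}).

There are two obstacles. First, the known proofs of (\ref{GT}) take averages
over random elements of the algebras, and an average of bounded elements of
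$L^p$ need not be bounded. Second, iteration arguments such as the one in
\cite{Pis78} require that the best constant be finite in advance. For
$C^*$-algebras without an approximation property there is no such information.
Haagerup avoids the issue by perturbing a point where the form attains its norm
with unitaries $e^{ita}$, but this step relies on convexity.

We keep the idea of unitary perturbation and replace the norming point by a
spectral argument. The tensor $z=\sum_k a_k\otimes b_k$ acts by multiplication
as an operator $T_z$ on the space of all bounded bilinear maps into $L^p$, and
the task is to bound $\|T_z\|$. We evaluate $\Phi$ along two coupled Brownian
motions in the algebras. The mean of the result is $e^{T_z}\Phi$, and its
fluctuation can be estimated by square functions. If $\|T_z\|$ were large, then
$w=T_z/\|T_z\|$ would have the property that $e^{P(w)}$ is almost a contraction
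for each real polynomial $P$ with $P(0)=0$. In the limit this forces $w$ to be
quasinilpotent. We can then invert the exponential series, as Krivine \cite{Kri}
inverts the sine, and obtain $w=0$, which is absurd. The use of products in
place of linear sums goes back to the Riesz products of Blei \cite{Blei}.
Since our argument is indirect, it gives no explicit value for the constant.

Section 2 fixes the notation. Section 3 contains a square function estimate for
linear and multilinear maps on arbitrary $C^*$-algebras. The Brownian motions
are introduced in Section 4, and the main theorem is proved in Section 5.
Section 6 treats jointly completely bounded maps. In Section 7 we turn to $L^0$
and to applications.

\section{Prerequisites}

All spaces are complex, and $0<p\le1$. We write $L^p=L^p(\Omega,\mu)$ with a
$\sigma$-finite measure $\mu$. Its quasi-norm is a $p$-norm, that is,
$\|f+g\|_p^p\le\|f\|_p^p+\|g\|_p^p$. For a finite-dimensional Hilbert space $H$
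with norm $|\cdot|$, the space $L^p(H)$ is defined as usual. The quasi-norm of a
multilinear map is its supremum over the product of the unit balls. Whenever
finitely many elements of $L^p$ are involved, we fix representatives of them and
argue pointwise on $\Omega$. The circle $\TT$ carries normalized Haar measure.

By a \emph{$p$-Banach algebra} we mean a unital algebra that is complete under a
submultiplicative $p$-norm with $\|1\|\le1$. If $f(t)=\sum_jf_jt^j$ is entire
and $\|w\|\le1$, then
\begin{equation}\label{calculus}
\|f(w)\|\le\|f\|_*:=\Big(\sum_j|f_j|^p\Big)^{1/p}<\infty,
\end{equation}
and $f\mapsto f(w)$ is an algebra homomorphism.

Throughout, $A$ and $B$ are $C^*$-algebras with unitizations $\tilde A$ and
$\tilde B$. For a finite family $a=(a_k)$ we put
\[
\|a\|_\rc:=\Big\|\frac12\sum_k(a_k^*a_k+a_ka_k^*)\Big\|^{1/2}.
\]
We call $a$ self-adjoint if all $a_k$ are. If $a_k=a_k'+ia_k''$ with
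self-adjoint $a_k',a_k''$, then
\begin{equation}\label{realparts}
\sum_k\big((a_k')^2+(a_k'')^2\big)=\frac12\sum_k(a_k^*a_k+a_ka_k^*).
\end{equation}

\begin{definition}
Let $\cS$ be the set of all elements $z=\sum_ka_k\otimes b_k$ of the algebraic
tensor product $A\otimes B$ with self-adjoint families $a$ and $b$. For
$z\in\cS$ let $\gamma(z)$ be the infimum of $\|a\|_\rc\|b\|_\rc$ over all such
representations.
\end{definition}

If $\gamma(z)<\delta^2$, then after rescaling there is a representation with
$\|a\|_\rc,\|b\|_\rc\le\delta$. Concatenating representations of this kind
shows that $\gamma$ is a seminorm on the real vector space $\cS$.

\begin{lemma}\label{lem_powers}
If $z\in\cS$ and $j\ge1$, then $z^j\in\cS$ and $\gamma(z^j)\le\gamma(z)^j$.
\end{lemma}
\begin{proof}
Let $z=\sum_{k=1}^na_k\otimes b_k$ with self-adjoint families. For a word
$\alpha=(k_1,\dots,k_j)$ write $a_\alpha=a_{k_1}\cdots a_{k_j}$, and likewise
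$b_\alpha$. Since $z^j$ is self-adjoint,
\[
z^j=\frac12\sum_\alpha(a_\alpha\otimes b_\alpha+a_\alpha^*\otimes b_\alpha^*)
=\sum_\alpha(a_\alpha'\otimes b_\alpha'-a_\alpha''\otimes b_\alpha'').
\]
By induction on $j$, both $\sum_\alpha a_\alpha^*a_\alpha$ and
$\sum_\alpha a_\alpha a_\alpha^*$ have norm at most $\|a\|_\rc^{2j}$, and the
same holds for $b$. Now apply (\ref{realparts}).
\end{proof}

Let $\cY$ be the space of bounded bilinear maps $A\times B\to L^p$. It is
complete and $p$-normed, so the bounded operators on $\cY$ form a $p$-Banach
algebra. For $u\in\tilde A$ and $v\in\tilde B$ we define operators on $\cY$ by
\[
(L_u\Phi)(x,y):=\Phi(xu,y),\qquad (R_v\Phi)(x,y):=\Phi(x,yv).
\]
Then $\|L_u\|\le\|u\|$, $\|R_v\|\le\|v\|$, $L_uL_{u'}=L_{uu'}$,
$R_vR_{v'}=R_{vv'}$ and $L_uR_v=R_vL_u$. Hence
\[
z=\sum_ka_k\otimes b_k\ \longmapsto\ T_z:=\sum_kL_{a_k}R_{b_k}
\]
is an algebra homomorphism on $A\otimes B$. Each $T_z$ is bounded, but the
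obvious bound depends on the number of terms.

\section{Square Functions}

We begin with the complex uniform convexity of Hilbert space, see
\cite{Wei,DGT}. The proof is short, so we include it.

\begin{lemma}\label{lem_PL}
For vectors $x,v$ in a Hilbert space,
\[
\int_\TT|x+\zeta v|^p\,d\zeta\ge\Big(|x|^2+\frac p2|v|^2\Big)^{p/2}.
\]
\end{lemma}
\begin{proof}
Choose $r\ge s\ge0$ with $r^2+s^2=|x|^2+|v|^2$ and $rs=|\langle v,x\rangle|$.
We may assume $r>0$. After a rotation of $\zeta$ we have
$|x+\zeta v|=|r+\zeta s|$. Parseval's identity for $(1+\zeta s/r)^{p/2}$ and
Bernoulli's inequality give
\[
\int_\TT|r+\zeta s|^p\,d\zeta\ge r^p\Big(1+\frac{p^2s^2}{4r^2}\Big)
\ge\Big(r^2+\frac p2s^2\Big)^{p/2}.
\]
From $rs\le|x||v|$ we get $r\ge|x|$. Therefore
$r^2+\frac p2s^2=\frac p2(|x|^2+|v|^2)+(1-\frac p2)r^2\ge|x|^2+\frac p2|v|^2$.
\end{proof}

The next proof uses a recursion of Rudin--Shapiro type, as in Fournier's proof
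of Paley's theorem \cite{Fou}. It produces a bounded analytic martingale; for
the role of such martingales in complex convexity see \cite{DGT,HP}.

\begin{Theorem}\label{thm_little}
Let $S:A\to L^p(H)$ be a bounded linear map and $a=(a_k)_{k=1}^n$ a
self-adjoint family in $A$. Then
\[
\Big\|\Big(\sum_k|Sa_k|^2\Big)^{1/2}\Big\|_p\le c_p\,\|S\|\,\|a\|_\rc,
\qquad c_p:=(2e/p)^{1/2}.
\]
\end{Theorem}
\begin{proof}
Assume $\|a\|_\rc\le1$. Fix $x\in A$ with $\|x\|\le1$ and an integer $m\ge1$.
Put $\tau=m^{-1/2}$ and $N=mn$, and extend $(a_j)$ periodically to
$1\le j\le N$. For $\zeta\in\TT^N$ define $P_0=0$, $Q_0=x$ and
\[
P_j=P_{j-1}+\tau\zeta_jQ_{j-1}a_j,\qquad
Q_j=Q_{j-1}-\tau\bar\zeta_jP_{j-1}a_j.
\]
In matrix form this reads
\[
(P_j,Q_j)=(P_{j-1},Q_{j-1})(1+\tau X_j),\qquad
X_j=\begin{pmatrix}0&-\bar\zeta_ja_j\\ \zeta_ja_j&0\end{pmatrix}.
\]
Here $X_j^*=-X_j$ and $-X_j^2=\operatorname{diag}(a_j^2,a_j^2)$. Let $Y$ be the
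ordered product of the factors $1+\tau X_j$ over one period. Expanding in
$\tau$, with all sums taken over this period, we find
\[
YY^*=1+\tau^2\Big(\sum_{j\ne l}X_jX_l-\Big(\sum_jX_j\Big)^2\Big)+O(\tau^3)
=1-\tau^2\sum_jX_j^2+O(\tau^3),
\]
where the error has norm at most $C_n\tau^3$. There are $m$ periods, so
\begin{equation}\label{PN}
\|P_N\|^2\le(1+m^{-1}+C_nm^{-3/2})^m\qquad\text{for all }\zeta\in\TT^N.
\end{equation}

Let $\overline H$ be the conjugate Hilbert space and $\lambda=(p/2)^{1/2}$. At
a fixed point of $\Omega$ consider the vectors
\[
Z_j:=\Big(SP_j,\ \big(\lambda\tau\,\overline{S(Q_ja_l)}\big)_{j<l\le N}\Big)
\in H\oplus\overline H^{\,N-j},\qquad 0\le j\le N.
\]
They depend only on $\zeta_1,\dots,\zeta_j$. Because of the conjugation,
$Z_j=\xi+\zeta_jv$ for $j\ge1$, where $\xi$ and $v$ do not depend on $\zeta_j$.
We have
\[
\xi=\Big(SP_{j-1},\ \big(\lambda\tau\,\overline{S(Q_{j-1}a_l)}\big)_{j<l\le N}\Big),
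\]
and the first component of $v$ is $\tau S(Q_{j-1}a_j)$. Lemma \ref{lem_PL}
yields
\[
\int_\TT|Z_j|^p\,d\zeta_j\ge
\big(|\xi|^2+\lambda^2\tau^2|S(Q_{j-1}a_j)|^2\big)^{p/2}=|Z_{j-1}|^p.
\]
Now $Z_N=SP_N$ and $|Z_0|^2=\lambda^2\sum_{k=1}^n|S(xa_k)|^2$. We apply the last
inequality for $j=N,\dots,1$ and integrate over $\Omega$ to obtain
\[
\lambda^p\Big\|\Big(\sum_{k=1}^n|S(xa_k)|^2\Big)^{1/2}\Big\|_p^p
\le\int_{\TT^N}\|SP_N\|_p^p\,d\zeta\le\|S\|^p\sup_\zeta\|P_N\|^p.
\]
Let $m\to\infty$ in (\ref{PN}), and then let $x$ run through an approximate
unit.
\end{proof}

\begin{corollary}\label{cor_multi}
Let $A_1,\dots,A_r$ be $C^*$-algebras, $\Psi:A_1\times\dots\times A_r\to L^p$ a
bounded $r$-linear map, and $a^{(i)}$ a finite self-adjoint family in $A_i$.
Then
\[
\Big\|\Big(\sum_{k_1,\dots,k_r}
\big|\Psi(a^{(1)}_{k_1},\dots,a^{(r)}_{k_r})\big|^2\Big)^{1/2}\Big\|_p
\le c_p^r\,\|\Psi\|\prod_{i=1}^r\|a^{(i)}\|_\rc.
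\]
\end{corollary}
\begin{proof}
Use induction on $r$ and apply Theorem \ref{thm_little} to the map
$u\mapsto(\Psi(a^{(1)}_{k_1},\dots,a^{(r-1)}_{k_{r-1}},u))_{k_1,\dots,k_{r-1}}$.
\end{proof}

\section{Brownian Motions in the Algebras}

Let $\beta_1,\dots,\beta_n$ be independent real Brownian motions, defined on a
probability space that is separate from $\Omega$, and put $\beta_0(t)=t$. For
words $\alpha$ in the letters $0,1,\dots,n$ the iterated It\^o integrals are
given by
\[
J_\emptyset(t):=1,\qquad J_{\alpha k}(t):=\int_0^tJ_\alpha(s)\,d\beta_k(s).
\]
For $I\subset\{1,\dots,j\}$ let $W_j(I)$ be the set of words of length $j$ whose
nonzero letters occupy exactly the positions in $I$.

\begin{lemma}\label{lem_ito}
For scalars $h_\alpha$ and $0\le t\le1$,
\[
\E\Big|\sum_{\alpha\in W_j(I)}h_\alpha J_\alpha(t)\Big|^2
\le\frac{t^j}{j!}\sum_{\alpha\in W_j(I)}|h_\alpha|^2.
\]
\end{lemma}
\begin{proof}
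This follows by induction on $j$. For the last integration use the It\^o
isometry if $j\in I$, and the Cauchy--Schwarz inequality together with $t\le1$
if $j\notin I$.
\end{proof}

Fix $z=\sum_{k=1}^na_k\otimes b_k$ with self-adjoint families and
$\|a\|_\rc,\|b\|_\rc\le\delta$. With $a_\alpha$, $b_\alpha$ as in Lemma
\ref{lem_powers}, set $U_0=1$, $V_0=1$ and
\[
U_j(t):=i^j\sum_{\alpha\in\{1,\dots,n\}^j}J_\alpha(t)\,a_\alpha,\qquad
V_j(t):=(-i)^j\sum_{\alpha\in\{1,\dots,n\}^j}J_\alpha(t)\,b_\alpha.
\]
Terms with a negative index are understood to be zero. For $j\ge1$ we have
\begin{equation}\label{sde}
dU_j=i\sum_{k=1}^nU_{j-1}a_k\,d\beta_k,\qquad
dV_j=-i\sum_{k=1}^nV_{j-1}b_k\,d\beta_k.
\end{equation}
Each of these processes takes values in a finite-dimensional space, so only
scalar stochastic calculus will be needed. By Doob's inequality and Lemma
\ref{lem_ito}, $\E\sup_{t\le1}\|U_j(t)\|\le2(n\delta)^j/\sqrt{j!}$, and
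similarly for $V_j$. Hence, almost surely,
\begin{equation}\label{abs_conv}
\sum_j\sup_{t\le1}\|U_j(t)\|^p+\sum_j\sup_{t\le1}\|V_j(t)\|^p<\infty.
\end{equation}
In particular $U(t):=\sum_jU_j(t)$ and $V(t):=\sum_jV_j(t)$ are continuous
processes in $\tilde A$ and $\tilde B$. Further, we define operators on $\cY$ by
\[
O_0:=T_z,\qquad O_k:=iL_{a_k}-iR_{b_k}\quad(1\le k\le n),\qquad
O_\alpha:=O_{\alpha_1}\cdots O_{\alpha_j}.
\]

\begin{lemma}\label{lem_BM}
The following statements hold almost surely.
\begin{itemize}
\item[(a)] $\|U(1)\|^2\le e^{\delta^2}$ and $\|V(1)\|^2\le e^{\delta^2}$.
\item[(b)] $L_{U(1)}R_{V(1)}=\sum_\alpha J_\alpha(1)\,O_\alpha$, where $\alpha$
runs through all words in $0,\dots,n$, and
$\sum_\alpha\|J_\alpha(1)O_\alpha\|^p<\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\sigma=\sum_ka_k^2$. It\^o's product rule and (\ref{sde}) give
\[
d(U_jU_l^*)=i\sum_k\big(U_{j-1}a_kU_l^*-U_ja_kU_{l-1}^*\big)\,d\beta_k
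+U_{j-1}\sigma U_{l-1}^*\,dt.
\]
When we sum over $j+l=m$ for a fixed $m$, the stochastic terms cancel. By
(\ref{abs_conv}) we may then sum over $m$, and we obtain
\[
U(t)U(t)^*=1+\int_0^tU(s)\sigma U(s)^*\,ds.
\]
Thus $\|U(t)\|^2\le1+\delta^2\int_0^t\|U(s)\|^2ds$, and Gronwall's lemma
applies. The argument for $V$ is the same.

(b) Put $\Lambda_m=\sum_{j+l=m}L_{U_j}R_{V_l}$, so that $\Lambda_0=1$ and
$\Lambda_m(0)=0$ for $m\ge1$. The product rule gives
\[
d\Lambda_m=\sum_{k=1}^n\Lambda_{m-1}O_k\,d\beta_k+\Lambda_{m-2}O_0\,dt.
\]
By induction, $\Lambda_m$ is the sum of $J_\alpha O_\alpha$ over the words of
weight $m$, where the letter $0$ has weight two and all other letters have
weight one. By (\ref{abs_conv}), $L_{U(1)}R_{V(1)}=\sum_m\Lambda_m(1)$. Finally,
with $M=\max_k\|O_k\|$, Lemma \ref{lem_ito} shows that
\[
\E\sum_\alpha\|J_\alpha(1)O_\alpha\|^p
\le\sum_j(n+1)^jM^{pj}(j!)^{-p/2}<\infty.
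\]
So the series converges in any order.
\end{proof}

The words that consist of zeros only contribute $e^{T_z}$ to the expansion in
(b). The next proposition estimates the other terms. Its point is that the
bound does not involve $n$. We write
\[
E_p(s):=\sum_{j\ge0}(j!)^{-p/2}s^j,
\]
which is an entire function.

\begin{proposition}\label{prop_exp}
Let $z\in\cS$ with $\gamma(z)<\delta^2$, and put $\theta=\|T_z\|$. Then
\[
\|e^{T_z}\|^p\le e^{p\delta^2}
+E_p\big(\theta^p+2(c_p\delta)^p\big)-E_p(\theta^p).
\]
\end{proposition}
\begin{proof}
Choose a representation of $z$ as above. Let $\Phi\in\cY$, $x\in A$ and
$y\in B$ have norm at most one. A \emph{pattern} $\pi$ of length $j$ consists of
a nonempty set $I\subset\{1,\dots,j\}$ and a choice of one of the algebras $A$,
$B$ for each position in $I$. There are $\binom jr2^r$ patterns of length $j$
with $|I|=r$.

For such a pattern we define an $r$-linear map with values in $L^p$ by
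\[
\Psi_\pi\big((u_l)_{l\in I}\big):=(N_1\cdots N_j\Phi)(x,y).
\]
Here $u_l$ lies in the algebra chosen at position $l$, the operator $N_l$ is
$L_{u_l}$ or $R_{u_l}$ accordingly, and $N_l=T_z$ for $l\notin I$. Clearly
$\|\Psi_\pi\|\le\theta^{j-r}$. For $\alpha\in W_j(I)$ let $h_{\pi,\alpha}\in L^p$
be the value of $\Psi_\pi$ at $u_l=a_{\alpha_l}$ or $u_l=b_{\alpha_l}$,
respectively, and put
\[
F_\pi:=\sum_{\alpha\in W_j(I)}J_\alpha(1)\,h_{\pi,\alpha}.
\]
We split each $O_k$, $k\ge1$, into its two summands. Lemma \ref{lem_BM}(b) then
gives, almost surely,
\begin{equation}\label{expansion}
\Phi\big(xU(1),yV(1)\big)=(e^{T_z}\Phi)(x,y)+\sum_\pi\epsilon_\pi F_\pi
\end{equation}
with unimodular constants $\epsilon_\pi$.

We estimate $F_\pi$ by taking the second moment at each point of $\Omega$.
Tonelli's theorem, Jensen's inequality, Lemma \ref{lem_ito} and Corollary
\ref{cor_multi} yield
\begin{align*}
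\E\|F_\pi\|_p^p&\le\int_\Omega\big(\E|F_\pi|^2\big)^{p/2}d\mu
\le(j!)^{-p/2}\Big\|\Big(\sum_\alpha|h_{\pi,\alpha}|^2\Big)^{1/2}\Big\|_p^p\\
&\le(j!)^{-p/2}(c_p\delta)^{rp}\,\theta^{(j-r)p}.
\end{align*}
By Lemma \ref{lem_BM}(a), the left-hand side of (\ref{expansion}) has quasi-norm
at most $e^{\delta^2}$. We solve (\ref{expansion}) for $(e^{T_z}\Phi)(x,y)$,
apply the $p$-triangle inequality and take expectations. This gives
\[
\|(e^{T_z}\Phi)(x,y)\|_p^p\le e^{p\delta^2}
+\sum_{j\ge1}(j!)^{-p/2}\sum_{r=1}^j\binom jr2^r(c_p\delta)^{rp}\theta^{(j-r)p}.
\]
The binomial theorem turns the right-hand side into the stated bound.
\end{proof}

\section{The Grothendieck Inequality}

Proposition \ref{prop_exp} contains the unknown quantity $\theta$ on its
right-hand side, so it does not bound $\theta$ directly. The following lemma
shows how to use it. That the spectral radius in a commutative $p$-normed
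algebra is subadditive is a fact from \.Zelazko's theory of these algebras
\cite{Zel}; we reprove it along the way.

\begin{lemma}\label{lem_spectral}
For $\nu\ge1$ let $w_\nu$ be an element of some $p$-Banach algebra with
$\|w_\nu\|\le1$. Assume that
\[
\limsup_{\nu\to\infty}\|e^{P(w_\nu)}\|\le1
\]
for every polynomial $P$ with real coefficients and $P(0)=0$. Then
$\|w_\nu\|\to0$.
\end{lemma}
\begin{proof}
On the algebra of entire functions of the variable $t$ define
\[
N(f):=\limsup_{\nu\to\infty}\|f(w_\nu)\|,\qquad
\rho(f):=\lim_{j\to\infty}N(f^j)^{1/j}.
\]
The functional $N$ is homogeneous and submultiplicative, and $N^p$ is
subadditive. So the limit exists, and $\rho(f)\le N(f)\le\|f\|_*$ by
(\ref{calculus}). The functional $\rho$ is homogeneous and submultiplicative,
and $\rho(f^j)=\rho(f)^j$.

Moreover, $\rho$ is subadditive. Indeed, let $r>\rho(f)$ and $s>\rho(g)$. There
is a constant $M$ with $N(f^l)\le Mr^l$ and $N(g^l)\le Ms^l$ for all $l\ge0$.
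Hence
\[
N\big((f+g)^j\big)^p\le M^{2p}\sum_{l=0}^j\Big(\binom jlr^ls^{j-l}\Big)^p
\le M^{2p}(j+1)(r+s)^{jp},
\]
which gives $\rho(f+g)\le r+s$.

We claim that $\rho(t)=0$. Otherwise the Hausdorff completion with respect to
$\rho$ is a commutative unital Banach algebra in which $t$ has spectral radius
$\rho(t)>0$. It then has a character $\chi$ with $\lambda:=\chi(t)\ne0$. Since
$|\chi(f)|\le\|f\|_*$ and Taylor polynomials converge with respect to
$\|\cdot\|_*$, we have $\chi(f)=f(\lambda)$ for all entire $f$. The hypothesis
gives $|e^{s\lambda}|\le1$ and $|e^{s\lambda^2}|\le1$ for all $s\in\R$. Thus
$\re\lambda=\re\lambda^2=0$, so $\lambda=0$. This contradiction proves the
claim.

Now fix $R>0$, and let $P_m(t)=\sum_{j=1}^m(-1)^{j+1}(Rt)^j/j$ be the Taylor
polynomial of $\log(1+Rt)$. Then
\[
e^{P_m(t)}=1+Rt+\sum_{j>m}e_{m,j}t^j,\qquad|e_{m,j}|\le R^j,
\]
because the coefficients of $e^{P_m}$ are dominated by those of
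$\exp(\sum_{j\ge1}(Rt)^j/j)=(1-Rt)^{-1}$. For fixed $m$ the series converges with
respect to $\|\cdot\|_*$, so we may apply the $p$-triangle inequality for $N$
termwise. We obtain
\[
R^pN(t)^p\le N(e^{P_m})^p+N(1)^p+\sum_{j>m}R^{jp}N(t^j)^p
\le2+\sum_{j>m}R^{jp}N(t^j)^p.
\]
Since $\rho(t)=0$, the last sum tends to zero as $m\to\infty$. Hence
$R^pN(t)^p\le2$ for all $R>0$, and so $N(t)=0$.
\end{proof}

We can now prove our main result.

\begin{Theorem}\label{thm_main}
For every $0<p\le1$ there is a constant $K_p$ with the following property. If
$A$ and $B$ are $C^*$-algebras and $\Phi:A\times B\to L^p(\mu)$ is a bounded
bilinear map, then
\[
\Big\|\sum_{k=1}^n\Phi(a_k,b_k)\Big\|_p\le K_p\,\|\Phi\|\,\|a\|_\rc\,\|b\|_\rc
\]
for all finite families $a=(a_k)_{k=1}^n$ in $A$ and $b=(b_k)_{k=1}^n$ in $B$.
\end{Theorem}
\begin{proof}
We first show that there is a constant $K$, depending only on $p$, such that
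$\|T_z\|\le K$ whenever $z\in\cS$ and $\gamma(z)\le1$. Suppose not. Then there
are algebras $A_\nu,B_\nu$, measures $\mu_\nu$ and tensors $z_\nu$ with
\[
\gamma(z_\nu)\le1,\qquad\kappa_\nu:=\|T_{z_\nu}\|\to\infty.
\]
Put $w_\nu=T_{z_\nu}/\kappa_\nu$, so that $\|w_\nu\|=1$.

Let $P(t)=\sum_{j=1}^ms_jt^j$ have real coefficients, and set
$z_\nu'=P(z_\nu/\kappa_\nu)$. By Lemma \ref{lem_powers}, $z_\nu'\in\cS$ and
\[
\gamma(z_\nu')\le\sum_{j=1}^m|s_j|\,\kappa_\nu^{-j}\to0.
\]
On the other hand $T_{z_\nu'}=P(w_\nu)$, so
$\theta_\nu:=\|T_{z_\nu'}\|\le\|P\|_*$. Choose $\delta_\nu\to0$ with
$\gamma(z_\nu')<\delta_\nu^2$. Proposition \ref{prop_exp} gives
\[
\|e^{P(w_\nu)}\|^p\le e^{p\delta_\nu^2}
+E_p\big(\theta_\nu^p+2(c_p\delta_\nu)^p\big)-E_p(\theta_\nu^p).
\]
The right-hand side tends to $1$, because $E_p$ is uniformly continuous on
bounded intervals. By Lemma \ref{lem_spectral} we get $\|w_\nu\|\to0$, which
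contradicts $\|w_\nu\|=1$. So the constant $K$ exists.

For self-adjoint families $a$ and $b$ we conclude that
\[
\Big\|\sum_k\Phi(xa_k,yb_k)\Big\|_p\le K\,\|\Phi\|\,\|a\|_\rc\|b\|_\rc
\qquad\text{if }\|x\|,\|y\|\le1.
\]
Letting $x$ and $y$ run through approximate units proves the assertion for such
families. General families are split into real and imaginary parts. This gives
four sums, and by (\ref{realparts}) we may take $K_p=4^{1/p}K$.
\end{proof}

The assumption that $\mu$ is $\sigma$-finite can be dropped. Indeed, the families
$a$ and $b$ generate separable subalgebras, and on these all values of $\Phi$
are supported in one $\sigma$-finite set. A quasi-Banach space is called
\emph{natural} if, for some $p>0$, it is isomorphic to a subspace of an
$\ell^\infty$-sum of spaces $L^p(\mu_i)$; one may always take $p\le1$. This
class contains all subspaces of $L$-convex quasi-Banach lattices \cite{Kal84},
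for instance weak $L^1$ and the Hardy spaces $H^p$. Applying Theorem
\ref{thm_main} in each coordinate gives the following.

\begin{corollary}
Inequality {\rm(\ref{GT})} holds for bounded bilinear maps from a product of two
$C^*$-algebras into a natural quasi-Banach space $X$, with a constant depending
only on $X$.
\end{corollary}

\begin{remark}
Some assumption on the range is needed, as the failure of decoupling in $S_p$
\cite{Kal05} indicates. The map $\Phi(s,t)=n^{-1}(s_it_j)_{i,j}$ from
$\ell^\infty_n\times\ell^\infty_n$ to $S_p$ has values of rank at most one, so
$\|\Phi\|=1$. The unit vectors satisfy $\|(e_k)\|_\rc=1$, whereas
$\|\sum_k\Phi(e_k,e_k)\|_{S_p}=n^{1/p-1}$.
\end{remark}

\section{Jointly Completely Bounded Maps}

For a bilinear map $\Phi:A\times B\to L^p$ and matrices $x\in M_d(A)$,
$y\in M_d(B)$ we set
\[
\Phi_d(x,y):=\sum_{i,j,k,l}\Phi(x_{ij},y_{kl})\,e_{ij}\otimes e_{kl}
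\in L^p(\mu;M_d\otimes M_d),
\]
where $M_d\otimes M_d$ carries the operator norm. We call $\Phi$ \emph{jointly
completely bounded} if $\|\Phi\|_\jcb:=\sup_d\|\Phi_d\|<\infty$. For scalar
forms the next theorem is, up to the constant, that of \cite{PS,HM}. Regev and
Vidick \cite{RV} deduced the scalar case from (\ref{GT}), and their reduction
carries over.

\begin{Theorem}\label{thm_jcb}
Let $0<p\le1$ and let $\Phi:A\times B\to L^p$ be jointly completely bounded.
Then for all finite families $(a_k)$, $(b_k)$ and all numbers $t_k>0$,
\begin{align*}
\Big\|\sum_k\Phi(a_k,b_k)\Big\|_p\le\frac{K_p}2\,\|\Phi\|_\jcb
&\Big(\Big\|\sum_ka_ka_k^*\Big\|+\Big\|\sum_kt_k^2a_k^*a_k\Big\|\Big)^{1/2}\\
\times&\Big(\Big\|\sum_kt_k^{-2}b_kb_k^*\Big\|+\Big\|\sum_kb_k^*b_k\Big\|\Big)^{1/2}.
\end{align*}
\end{Theorem}
\begin{proof}
Let $h_d=\sum_{i=1}^d1/i$ and $\psi_i=(ih_d)^{-1/2}$. Testing $\Phi_d$ against
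the unit vector $\sum_i\psi_i\,e_i\otimes e_i$ shows that
\[
\Psi(x,y):=\sum_{i,j=1}^d\psi_i\psi_j\,\Phi(x_{ij},y_{ij})
\]
is a bilinear map on $M_d(A)\times M_d(B)$ with $\|\Psi\|\le\|\Phi\|_\jcb$.

Following \cite{RV}, let $\ell_{ij}(t)$, $1\le i,j\le d$, be the length of
$[i-1,i)\cap[(j-1)t^2,jt^2)$. The row sums of this matrix are at most $1$, and
its column sums are at most $t^2$. Moreover,
\[
m_d(t):=\frac1t\sum_{i,j}\psi_i\psi_j\ell_{ij}(t)
=\frac1{t\,h_d}\int_0^{d\min\{1,t^2\}}
\frac{ds}{\sqrt{\lceil s\rceil\lceil s/t^2\rceil}}\to1
\qquad(d\to\infty),
\]
since the integrand is bounded and asymptotic to $t/s$ as $s\to\infty$. Put
\[
x_{kij}=\ell_{ij}(t_k)^{1/2}\,a_k\otimes e_{ij},\qquad
y_{kij}=t_k^{-1}\ell_{ij}(t_k)^{1/2}\,b_k\otimes e_{ij}.
\]
Summing over $k,i,j$, we find
\begin{align*}
\sum x_{kij}x_{kij}^*&\le\sum_ka_ka_k^*\otimes1,&
\sum x_{kij}^*x_{kij}&\le\sum_kt_k^2a_k^*a_k\otimes1,\\
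\sum y_{kij}y_{kij}^*&\le\sum_kt_k^{-2}b_kb_k^*\otimes1,&
\sum y_{kij}^*y_{kij}&\le\sum_kb_k^*b_k\otimes1,
\end{align*}
and $\sum\Psi(x_{kij},y_{kij})=\sum_km_d(t_k)\Phi(a_k,b_k)$. It remains to apply
Theorem \ref{thm_main} to $\Psi$ and to let $d\to\infty$.
\end{proof}

\section{Bilinear Maps into $L^0$}

In this section $\mu$ is a probability measure, and $L^0$ is the space of
measurable functions with the topology of convergence in measure. We denote the
closed unit balls of the algebras by $A_1$ and $B_1$. The passage from $L^0$ to
$L^p$ rests on a bilinear form of Nikishin's exhaustion argument \cite{Nik}.

\begin{lemma}\label{lem_nik}
Let $\Phi:A\times B\to L^0$ be bilinear, and let $t,\eta>0$. Assume that
$\mu(|\Phi(x,y)|>t)\le\eta$ for all $x\in A_1$, $y\in B_1$. Then there is a set
$E$ with $\mu(E)\ge1-4\eta$ such that $\|1_E\Phi(x,y)\|_{1/4}\le16t$ for all
$x\in A_1$, $y\in B_1$.
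\end{lemma}
\begin{proof}
Take finitely many $x_k\in A_1$, $y_k\in B_1$ and $\lambda_k\ge0$ with
$\sum_k\lambda_k\le1$, and put $M=\max_k\lambda_k^2|\Phi(x_k,y_k)|$. With
independent random signs let $X=\sum_k\varepsilon_k\lambda_kx_k\in A_1$ and
$Y=\sum_k\varepsilon_k'\lambda_ky_k\in B_1$. Fix a point of $\Omega$ and an index
$k$ at which the maximum is attained there. The average of
$\varepsilon_k\varepsilon_k'\Phi(X,Y)$ over the four values of
$(\varepsilon_k,\varepsilon_k')$ equals $\lambda_k^2\Phi(x_k,y_k)$. Hence
$|\Phi(X,Y)|\ge M$ with probability at least $1/4$, and Fubini's theorem gives
\begin{equation}\label{maxineq}
\mu(M>t)\le4\eta.
\end{equation}

Call a set $F$ of positive measure \emph{bad} if $\mu(F)^2|\Phi(x,y)|>t$ almost
everywhere on $F$ for some $x\in A_1$, $y\in B_1$. Choose a maximal family
$(F_k)$ of disjoint bad sets. It is countable, and (\ref{maxineq}) with
$\lambda_k=\mu(F_k)$ shows that its union has measure at most $4\eta$. The
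complement $E$ contains no bad set. Therefore
$\mu(E\cap\{|\Phi(x,y)|>s\})\le(t/s)^{1/2}$ for all $s>0$, and
\[
\int_E|\Phi(x,y)|^{1/4}d\mu\le\int_0^\infty\min\{1,t^{1/2}u^{-2}\}\,du
=2t^{1/4}.\qedhere
\]
\end{proof}

\begin{Theorem}\label{thm_L0}
Let $A$ and $B$ be $C^*$-algebras and $\Phi:A\times B\to L^0$ a continuous
bilinear map.
\begin{itemize}
\item[(a)] The set of all sums $\sum_k\Phi(a_k,b_k)$ with
$\|a\|_\rc,\|b\|_\rc\le1$ is bounded in $L^0$.
\item[(b)] The convex hull of $\Phi(A_1\times B_1)$ is bounded in $L^0$, and
$\Phi$ induces a continuous linear map on the completed projective tensor
product $A\widehat\otimes B$.
\item[(c)] For every $\varepsilon>0$ there is a set $E$ with
$\mu(E)\ge1-\varepsilon$ such that $1_E\Phi$ is a bounded bilinear map into weak
$L^1$.
\end{itemize}
\end{Theorem}
\begin{proof}
(a) By continuity, the hypothesis of Lemma \ref{lem_nik} holds for each $\eta>0$
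with some $t$. Theorem \ref{thm_main} with $p=1/4$, applied to $1_E\Phi$, bounds
the sums in $L^{1/4}(E)$. Since $\mu(E)\ge1-4\eta$ and $\eta$ is arbitrary, they
are bounded in measure.

(b) A convex combination $\sum_k\lambda_k\Phi(x_k,y_k)$ is one of the sums in
(a), with $a_k=\lambda_k^{1/2}x_k$ and $b_k=\lambda_k^{1/2}y_k$. So the
linearization of $\Phi$ is continuous for the projective norm. It extends to the
completion because $L^0$ is complete.

(c) Nikishin's theorem (\cite{Nik}, see also \cite[Chapter III.H]{Woj}) states
that for a continuous linear map $S$ from a Banach space to $L^0$ and
$\varepsilon>0$ there is a set $E$ with $\mu(E)\ge1-\varepsilon$ such that $1_ES$
is bounded into weak $L^1$. We apply it to the map in (b).
\end{proof}

\begin{remark}
The following examples show the limits of Theorem \ref{thm_L0}. Let
$(\vartheta_k)_{k\ge1}$ be independent standard symmetric $s$-stable variables.
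Then $c\mapsto\sum_kc_k\vartheta_k$ is continuous from $\ell^s$ to $L^0$, and
$n^{-1}\sum_{k\le n}\vartheta_k$ has the law of $n^{1/s-1}\vartheta_1$.
\begin{itemize}
\item[(a)] Weak $L^1$ cannot be replaced by $L^1$. Take $s=1$ and
$\Phi(f,g)=\sum_k\hat f(k)\hat g(k)\vartheta_k$ on $C(\TT)\times C(\TT)$. If
$\mu(E)>0$, then by independence $\int_E\min\{|\vartheta_k|,R\}\,d\mu$ tends to
$\mu(E)\int\min\{|\vartheta_1|,R\}\,d\mu$ as $k\to\infty$. This is unbounded in
$R$, so $\sup_k\int_E|\vartheta_k|\,d\mu=\infty$.
\item[(b)] Part (b) of the theorem fails for trilinear maps on $C(\TT)$. Take
$s=2/3$ and the map $\sum_k\hat f(k)\hat g(k)\hat h(k)\vartheta_k$.
\item[(c)] Part (b) also fails for bilinear maps on general Banach spaces. Take
$s=1/2$ and the map $\sum_kx_ky_k\vartheta_k$ on $\ell^1\times\ell^1$.
\end{itemize}
\end{remark}

We close with a consequence for scalar forms. The usual dual formulation of
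(\ref{GT}) provides a random pair of contractions that recovers a fixed multiple
of $\sum_k\varphi(a_k,b_k)$ \emph{on average}, simultaneously for all forms
$\varphi$. That leaves open the possibility that the average comes from rare
events. By Theorem \ref{thm_main}, the pair can be chosen to succeed with a
fixed probability.

\begin{corollary}
There is an absolute constant $c>0$ with the following property. Let $A$ and $B$
be finite-dimensional $C^*$-algebras, and let $a=(a_k)$, $b=(b_k)$ satisfy
$\|a\|_\rc,\|b\|_\rc\le1$. Then there is a probability measure $\PP$ on
$A_1\times B_1$ such that, for every bilinear form $\varphi$ on $A\times B$,
\[
\PP\Big\{(x,y):|\varphi(x,y)|\ge c\,\Big|\sum_k\varphi(a_k,b_k)\Big|\Big\}
\ge\frac1{16}.
\]
\end{corollary}
\begin{proof}
It suffices to consider the set $\mathcal F$ of forms with
$\sum_k\varphi(a_k,b_k)=1$, and we may assume that it is nonempty. Put
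$t=(300K_{1/4})^{-1}$. Let $\mu$ be a finitely supported probability measure on
$\mathcal F$, and define $\Phi(x,y)(\varphi)=\varphi(x,y)$. Suppose that
$\mu(|\Phi(x,y)|>t)\le1/8$ for all $(x,y)\in A_1\times B_1$. Then Lemma
\ref{lem_nik} and Theorem \ref{thm_main} give a set $E$ with $\mu(E)\ge1/2$ and
\[
\frac1{16}\le\mu(E)^4=\Big\|1_E\sum_k\Phi(a_k,b_k)\Big\|_{1/4}\le16\,t\,K_{1/4},
\]
which is false. So for each such $\mu$ there is a pair $(x,y)$ with
\[
\int\min\{1,|\varphi(x,y)|/t\}\,d\mu(\varphi)\ge\frac18.
\]
The integrand is continuous on the compact set $A_1\times B_1$. The minimax
theorem \cite{Fan} therefore provides a probability measure $\PP$ with
$\int\min\{1,|\varphi|/t\}\,d\PP\ge1/8$ for all $\varphi\in\mathcal F$. It
follows that $\PP(|\varphi|\ge t/16)\ge1/16$, and we take $c=t/16$.
\end{proof}

\end{document}
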